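\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}

\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\KC}{\mathsf{K}}
\newcommand{\loss}{\mathsf{loss}}
\newcommand{\rec}{\mathsf{rec}}
\newcommand{\mac}{\mathsf{tag}}

\title{Learning Speedups in Valiant's Model:\\ Optimal Prediction, Hitting Sets and Random 3SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the hardness of learning Boolean circuits in Valiant's model, where the distribution of the examples is arbitrary and the resources are polynomial. All algorithms below are non-uniform. We show:

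\medskip
\noindent\textbf{An Optimal Speedup.} If circuits can be weakly learned, even with membership queries, then every efficiently evaluable class of $2^b$ concepts can be efficiently learned to expected error $b/(m+1)$ from $m$ random examples. More generally, one efficient next-bit predictor, given any sampler, assigns to \emph{every} string at least a $1-1/\poly$ fraction of its true probability.

\medskip
\noindent\textbf{A Dichotomy between Learning and Hitting Sets.} Circuits are hard to learn if and only if there is an auxiliary-input hitting set generator that stretches by a single bit.

\medskip
\noindent\textbf{Learning is Equivalent to Optimal Compression.} Circuits are learnable if and only if every string $x$ can be efficiently compressed, given any side information $y$, to $\KC^t(x\mid y)+O(\log t)$ bits.

\medskip
\noindent\textbf{Hardness of Learning from Feige's Hypothesis.} Random 3CNFs can be efficiently refuted with $5.2n$ clauses if circuits are learnable, with $O(n)$ clauses if formulas are learnable, and with $n^{1+\varepsilon}$ clauses if DNFs are learnable. The earlier reduction from refuting random $k$-SAT needed hardness with $n^{f(k)}$ clauses, where $f(k)\to\infty$.
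\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

What is the weakest assumption under which learning is hard? The question goes back to the paper in which Valiant \cite{Val84} defined efficient learning. In his model the learner sees examples from an unknown and arbitrary distribution, labelled by an unknown small circuit. It may answer with any efficient hypothesis that predicts further labels.

The known sufficient conditions are of two kinds. The first is cryptographic: one-way functions make circuits hard to learn \cite{GGM86}, and so do their auxiliary-input variants \cite{ABX08}. The second is the hardness of \emph{refutation}, the task of certifying that a random object has no short explanation. Examples are the absence of natural proofs and the hardness of refuting random $k$-SAT \cite{DLS14,DS16}. Assumptions of the second kind are attractive because a refuter may never reject an object that does have an explanation. The objects that defeat it can therefore be rare, and nobody has to be able to generate them.

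However, refutation assumptions have had to be quantitatively very strong. A learner may use any polynomial number of examples, so the direct argument only detects data that is compressible by a large polynomial factor. For pseudorandom generators this is no obstacle, since one bit of stretch can be increased at will by using outputs as seeds. For refutation that step fails, because an output need not be one of the rare hard seeds. It has thus been unclear whether a learner can detect that a string is compressible by half, or refute a random 3CNF with $O(n)$ clauses.

We show that, with advice, it can do both. It can even detect compressibility by one bit.

\begin{theorem}[Optimal Speedup, Informal Version]\label{t:i-speedup}
If circuits are weakly learnable with membership queries, then there is an efficient next-bit predictor $P$ such that, for every sampling circuit $Q$ and every string $x$,
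\[
\prod_i P(x_i\mid Q,x_{<i})\;\ge\;(1-1/\poly)\cdot\Pr[Q\text{ outputs }x].
\]
Consequently, every efficiently evaluable class of $2^b$ concepts is efficiently learnable, without queries, to expected error $b/(m+1)$ from $m$ examples.
\end{theorem}

The last bound is that of the Halving algorithm, which enumerates the class. It does not depend on the dimension, on the cost of evaluating a concept, or on the sample complexity of the original learner.

Our starting point is the work of Oliveira and Santhanam \cite{OS17}. They proved a speedup lemma, an equivalence between learning and non-trivial compression, and a non-uniform dichotomy between learning and pseudorandom functions. Those results concern the uniform distribution, membership queries and super-polynomial running times. We obtain results of all three types for general circuits in Valiant's polynomial-time, distribution-free model, with essentially optimal parameters.

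\subsection{Summary of Results}

\noindent\textbf{A Dichotomy between Learning and Hitting Sets.}\smallskip

To \emph{break} a circuit $G\colon\bits^b\to\bits^{b+1}$ as a hitting set generator is to accept a constant fraction of all $(b+1)$-bit strings while accepting no output of $G$. Auxiliary-input hitting set generators exist if no efficient algorithm, given $G$, does this for every $G$.

\begin{theorem}[Dichotomy, Informal Version]\label{t:i-dichotomy}
Circuits are hard to learn if and only if auxiliary-input hitting set generators with one bit of stretch exist.
\end{theorem}

\medskip
\noindent\textbf{Learning is Equivalent to Optimal Compression.}\smallskip

Let $\KC^t(x\mid y)$ be the length of a shortest program that prints $x$ from $y$ in $t$ steps, and let $\KC(x\mid y)$ be the same quantity without a time bound.

\begin{theorem}[Equivalences, Informal Version]\label{t:i-equiv}
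The following are equivalent: circuits are learnable from random examples; circuits are weakly learnable with membership queries; every $x$ can be efficiently compressed given $y$ to $\KC^t(x\mid y)+O(\log t)$ bits; one can efficiently distinguish $\KC^t(x\mid y)\le j$ from $\KC(x\mid y)>j+O(\log t)$ in the worst case.
\end{theorem}

These statements are all false if one-way functions exist. Their main use is in the contrapositive. The smallest failure of efficient prediction, compression or sample-efficient learning already implies that circuits cannot be learned at all.

\medskip
\noindent\textbf{Hardness of Learning from Feige's Hypothesis.}\smallskip

Feige \cite{Fei02} conjectured that for no constant $\Delta$ can random 3CNFs with $n$ variables and $\Delta n$ clauses be efficiently refuted. Known polynomial-time algorithms need about $n^{1.5}$ clauses \cite{FO07}. A local version of our construction applies to the classes of most interest in learning theory.

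\begin{theorem}[Refutation from Learning, Informal Version]\label{t:i-feige}
Polynomial-size circuits refute random 3CNFs
\begin{itemize}
\item[(i)] with $5.2n$ clauses, if circuits are learnable;
\item[(ii)] with $O(n)$ clauses, if Boolean formulas or finite automata are learnable;
\item[(iii)] with $n^{1+\varepsilon}$ clauses for every $\varepsilon>0$, if DNFs with $\omega(\log n)$ terms are learnable.
\end{itemize}
\end{theorem}

\noindent\textbf{Remark.} Our reductions use advice, as does the dichotomy in \cite{OS17}. Even to rule out uniform learners, we need Feige's hypothesis against circuits. We do not base the hardness of learning on $\mathsf{NP}\not\subseteq\mathsf{P}/\poly$, and we do not derive one-way functions from it.

\subsection{Related Work}

\subsubsection{Characterizations of the Hardness of Learning}

Hardness of learning on average over efficiently sampled targets corresponds to one-way functions \cite{IL90,BFKL93,HN23}. For worst-case targets, even auxiliary-input one-way functions are not necessary relative to an oracle \cite{Xia09}. The closest results to Theorem \ref{t:i-dichotomy} are those of Vadhan \cite{Vad17} and Nanashima \cite{Nan20}. Vadhan showed that learning is equivalent to distinguishing realizable from random labels on a sufficiently large polynomial number of examples. Nanashima characterized its hardness by a variant of hitting set generators designed for this purpose. The easy direction of Theorem \ref{t:i-dichotomy} is their argument. The new direction is that an arbitrary generator with minimal stretch suffices.

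\subsubsection{Learning and Meta-Complexity}

Natural proofs give learners with queries under the uniform distribution \cite{CIKK16}. Average-case algorithms for $\mathsf{NP}$, or for $\KC^t$, give learners under samplable distributions \cite{HN21,GK23} and efficient inductive inference \cite{HN25}. Gap problems for conditional $\KC^t$ are tied to chain rules in \cite{KK25}. See \cite{GNO26} for a survey. We go from a distribution-free learner to compression with additive logarithmic loss.

Angluin and Kharitonov \cite{AK95} removed membership queries assuming one-way functions. For general circuits and non-uniform learners, Theorem \ref{t:i-equiv} needs no assumption. Gaps between efficient and unrestricted sample complexity are known under cryptographic assumptions \cite{DGR99} and refutation assumptions \cite{DLS13}. Theorem \ref{t:i-speedup} is a converse for gaps above the bound $b/(m+1)$.

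\subsubsection{Hardness of Learning Restricted Classes}

Formulas and automata are hard to learn under number-theoretic assumptions \cite{KV94}. DNFs are hard to learn assuming local pseudorandom generators \cite{DV21} or subexponential hardness of LWE \cite{Var26}. The closest result to Theorem \ref{t:i-feige} is due to Daniely and Shalev-Shwartz \cite{DS16}, following \cite{DLS14}. They obtain hardness for $\omega(\log n)$-term DNFs by assuming that random $k$-CNFs with $n^{f(k)}$ clauses are hard to refute, for some $f(k)\to\infty$. Their reduction is uniform. Ours is not, but it needs only one width $k$ and one exponent $1+\varepsilon$.

\subsection{Main Techniques}

\subsubsection{Overview}

The proofs go through \emph{hinted generators}. Such a generator computes a pseudorandom string from a shorter secret key and a public hint. The joint distribution of key and hint is arbitrary, and need not be efficiently samplable. We combine this notion with the following known tools.

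\medskip
\noindent\textbf{Min-Max with Small Support} \cite{Alt94,LY94}. As in \cite{BSW03,OS17}, it turns worst-case hardness into a hard distribution.

\medskip
\noindent\textbf{Next-Bit Pseudoentropy} \cite{HRV13,VZ12}. Hardness of prediction under logarithmic loss gives pseudoentropy, which can be extracted from many independent copies.

\medskip
\noindent\textbf{Trees and Correction Words.} We use the tree of \cite{GGM86}, with public masks resembling those in function secret sharing \cite{BGI15}. Authenticating examples to defeat queries is the idea of \cite{AK95}.

\medskip
\noindent\textbf{Decoy Constraints.} Replacing satisfied constraints by fresh ones, and writing literals in unary, come from \cite{DS16}. Self-composition is the usual way to stretch local pseudorandom generators (see \cite{App13}).

\subsubsection{Sketch of Proofs}

\noindent\textbf{Theorems \ref{t:i-speedup}--\ref{t:i-equiv}.} If the predictor does not exist, we construct a hinted generator with positive stretch. Its outputs cannot serve as keys. Instead we place an \emph{independent hard key at every node} of a tree, and use the output of each node as a one-time pad for the keys of its children. An example lists the ciphertexts and hints along one path. The target concept knows only the root and decrypts its way down. This is where we use that the model is distribution-free: the many hard keys are stored in the distribution, whose complexity is not charged to the concept. The concept grows with the depth of the tree, while the number of unpredictable labels grows exponentially with the depth.

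\medskip
\noindent\textbf{Theorem \ref{t:i-feige}.} Part (i) follows from the predictor. For the other parts, each node holds a satisfiable formula that is hard to refute, and its key is a satisfying assignment. We publish blocks of its clauses next to fresh random blocks, in random order. The assignment usually reveals the order by falsifying the fresh block. This gives a pad whose bits are decoded by monotone formulas of constant size. The arity of the tree grows with the clause density, while the decoding cost per level does not.

\section{Preliminaries and Notation}\label{s:prelim}

\subsection{Circuits and Learning}

Logarithms are in base $2$, and $U_\ell$ is uniform on $\bits^\ell$. Circuits have fan-in two, and their size counts inputs, gates and outputs. A randomized circuit may draw uniform integers from an interval. (Using fair coins instead changes probabilities by exponentially small amounts.) Two random variables are \emph{$(S,\delta)$-indistinguishable} if no circuit of size $S$ has acceptance probabilities on them that differ by more than $\delta$. We repeatedly use that randomness independent of a distinguisher's input can be fixed and hardwired, however hard it is to sample.

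\begin{definition}[Learners]\label{d:learner}
Let $\mathcal C$ be a class of functions $\bits^d\to\bits$. A \emph{$T$-learner} for $\mathcal C$ is a randomized circuit of size at most $T$ with the following property. For every $f\in\mathcal C$ and every distribution $\mu$, given independent examples $(x,f(x))$ with $x\sim\mu$, it outputs a circuit $h$ of size at most $T$ such that
\[
\Pr_{h,\;x\sim\mu}[h(x)=f(x)]\ge 1/2+1/T.
\]
A learner \emph{with membership queries} may also have oracle gates for $f$.
\end{definition}

A $T$-learner uses at most $T$ examples and $T$ queries. Circuits are \emph{weakly learnable} if for all $d\le s$ the $d$-input circuits of size at most $s$ have a $\poly(s)$-learner. They are \emph{PAC learnable} if a randomized circuit of size $\poly(s/\varepsilon\delta)$ achieves error $\varepsilon$ with probability $1-\delta$. Queries are allowed only when we say so.

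Fix an efficient universal machine. Then $\KC^t(x\mid y)$ is the least length, at most $t$, of a program that outputs $x$ on input $y$ within $t$ steps. It is $\infty$ if there is no such program.

\subsection{Predictors and Hinted Generators}

An \emph{$s$-sampler} is a circuit $Q$ with $s$ inputs, $s$ outputs and at most $s$ gates. We write $p_Q(x)=\Pr[Q(U_s)=x]$. A \emph{context} is a pair $(Q,u)$ with $|u|<s$.

\begin{definition}[Predictors]
An \emph{$(s,\eta)$-predictor} is a circuit that maps each context $(Q,u)$ to a dyadic rational $P(1\mid Q,u)=1-P(0\mid Q,u)$ in $(0,1)$, such that for every $s$-sampler $Q$ and every $x\in\bits^s$,
\[
P_Q(x):=\prod_{i=1}^{s}P(x_i\mid Q,x_{<i})\;\ge\;(1-\eta)\,p_Q(x).
\]
\end{definition}

The guarantee extends to samplers with fewer inputs and $n\le s$ outputs. Pad the output with zeros and keep the first $n$ factors. Then $P_Q$ is a probability distribution on $\bits^n$.

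\begin{definition}[Hinted Generators]
A \emph{hinted generator} is a circuit $G$ with $\ell$ outputs, together with an arbitrary joint distribution of a key $K\in\bits^\kappa$ and a hint $Z$. Its \emph{stretch} is $\ell-\kappa$, and its size is that of $G$. It is \emph{$(S,\delta)$-secure} if $(Z,G(K,Z))$ is $(S,\delta)$-indistinguishable from $(Z^*,U_\ell)$, for some $Z^*$ independent of $U_\ell$.
\end{definition}

\subsection{Probability and Games}

We use the min-max theorem for continuous convex-concave functions on compact convex subsets of Euclidean space, and three standard facts.

\begin{fact}[Tail Bounds]\label{f:tail}
Let $X$ be a sum of $N$ independent non-negative variables $X_j$. If all $X_j\le s$, then each one-sided deviation of $X$ from its mean by $\Gamma$ has probability at most $\exp(-2\Gamma^2/(Ns^2))$. If all $\E X_j^2\le v$, then $\Pr[X\le\E X-\Gamma]\le\exp(-\Gamma^2/(2Nv))$.
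\end{fact}

The first bound is Hoeffding's. The second follows by the exponential moment method from $e^{-x}\le1-x+x^2/2$ for $x\ge0$.

\begin{fact}[Small Support \cite{Alt94,LY94}]\label{f:sparse}
A convex combination of functions $\Omega\to[-1,1]$ is within $\gamma$, at every point, of an average of $O(\log(2|\Omega|)/\gamma^2)$ of these functions.
\end{fact}

\begin{fact}[Leftover Hash Lemma, cf.\ \cite{HILL99}]\label{f:lhl}
Suppose that $\Pr[Y=y\mid C=c]\le2^{-\ell-\Gamma}$, except with probability $\gamma$ over $(c,y)\sim(C,Y)$. Let $A$ be an independent random function into $\bits^\ell$ under which any two distinct points collide with probability at most $2^{-\ell}$. Then $(C,A,A(Y))$ is within statistical distance $\gamma+2^{-\Gamma/2}$ of $(C,A,U_\ell)$.
\end{fact}

\section{Learning versus Hinted Generators}\label{s:tree}

\subsection{Increasing the Stretch}

\begin{lemma}[One bit of stretch suffices]\label{l:chain}
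Suppose there is an $(S,\delta)$-secure hinted generator of size $g$ with positive stretch. For every $\ell$ there is an $(S-O(\ell g),\ell\delta)$-secure hinted generator of size $O(\ell g)$ with the same key length and $\ell$ outputs.
\end{lemma}

\begin{proof}
Truncate the output to $\kappa+1$ bits. Draw independent pairs $(K_i,Z_i)$ for $i\in[\ell]$, and write $G(K_i,Z_i)=(P_i,b_i)$ with $b_i\in\bits$. Put $K_{\ell+1}=0^\kappa$. The new key is $K_1$, the hint is $(Z_i,P_i\oplus K_{i+1})_{i\le\ell}$, and the output is $b_1\cdots b_\ell$. The output is computed by recovering the keys in order.

In hybrid $j$, replace $(Z_i,P_i,b_i)$ by an independent copy of $(Z^*,U_{\kappa+1})$ for each $i\le j$. In hybrid $\ell$ the output is uniform and independent of the hint. Compare hybrids $j-1$ and $j$. If $j>1$, then $P_{j-1}$ is uniform and is used only in $P_{j-1}\oplus K_j$, so this word may be replaced by a fresh uniform string. For every $j$, the hint and output are now computed by a circuit of size $O(\ell g)$ from $(Z_j,P_j,b_j)$ and independent randomness. Hence the two hybrids are $(S-O(\ell g),\delta)$-indistinguishable.
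\end{proof}

\subsection{A Tree of Independent Keys}

\begin{lemma}[Learners break hinted generators]\label{l:tree}
There is a constant $c_1$ for which the following holds. Let $g,\lambda\ge2$ be integers with $(g\lambda)^{c_1}\le T:=2^\lambda$. Suppose that, for every number of inputs, circuits of size at most $(g\lambda)^{c_1}$ have a $T$-learner with membership queries. Then no hinted generator of size at most $g$ with positive stretch is $(T^{c_1},T^{-c_1})$-secure.
\end{lemma}

\begin{proof}
Suppose that one is. Let $\tau=3\lambda+3$ and $D=2\lambda+3$. Lemma \ref{l:chain} gives a generator $G$ of size $\poly(g\lambda)$ with $\ell=2\kappa+4\tau$ outputs. For $\alpha,\beta\in\mathbb F_{2^\tau}$ and a bit string $w$, let
\[
\mac_{\alpha,\beta}(w)=\beta+\sum_{j=1}^{|w|}w_j\alpha^j .
\]

\noindent\textbf{Construction.} For each node $v\in\bits^{\le D}$, draw an independent pair $(K_v,Z_v)$ and let $R_v=G(K_v,Z_v)$. For an internal node $u$, split $R_u$ into two triples $(P_v,\alpha_v,\beta_v)$, one for each child $v$, where $|P_v|=\kappa$. The \emph{record} of $v$ is
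\[
\rec_v=\big(Z_v,\;C_v,\;\mac_{\alpha_v,\beta_v}(Z_v,C_v)\big),\qquad C_v=P_v\oplus K_v .
\]
For a leaf $a$, the point $x_a$ consists of $a$ and the $D$ records on the path to $a$. Its label $y_a$ is the first bit of $R_a$. Let $\mu$ be uniform on these $2^D=8T^2$ points.

The target $f$ has the string $R$ of the root hardwired. On input $(a,r_1,\dots,r_D)$, it does the following for $j=1,\dots,D$. It selects the triple $(P,\alpha,\beta)$ of $R$ indicated by $a_j$, and parses $r_j$ as $(z,c,t)$. If $t\ne\mac_{\alpha,\beta}(z,c)$, it outputs $0$. Otherwise it replaces $R$ by $G(P\oplus c,z)$. At the end it outputs the first bit of $R$. Thus $f(x_a)=y_a$. For large enough $c_1$, the size of $f$ is at most $(g\lambda)^{c_1}$. In particular, $\ell$ and the length of a point are at most $T$.

\medskip
\noindent\textbf{The experiment.} The \emph{table} consists of all records, all pairs $(\alpha_v,\beta_v)$, and all labels. Given a table, run the learner on examples $(x_a,y_a)$ for random leaves $a$. Answer a query $x_a$ by $y_a$, and every other query by $0$. Call a query $(a,r_1,\dots,r_D)\ne x_a$ a \emph{forgery} if its first record that differs from the table, say at node $v$, has a correct tag under $(\alpha_v,\beta_v)$. Accept if a forgery occurs, or if the hypothesis satisfies $h(x_a)=y_a$ at a fresh random leaf. This experiment has circuits of size $\poly(T)$.

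On the real table, all answers before the first forgery agree with $f$. The experiment therefore accepts with probability at least $1/2+1/T$.

\medskip
\noindent\textbf{The ideal table.} Now replace every $(Z_v,R_v)$ by an independent copy of $(Z^*,U_\ell)$. The labels become uniform and independent of the records. The learner sees at most $2T$ of them, so it predicts correctly with probability at most $1/2+T/2^D=1/2+1/(8T)$.

Each $\beta_v$ masks its tag, so the learner's view is independent of the elements $\alpha_v$. A forgery must change $(Z_v,C_v)$, and then $\alpha_v$ must be a root of a non-zero polynomial of degree at most $T$ determined by the records and the query. Hence a forgery occurs with probability at most $T^2/2^\tau=1/(8T)$. The experiment accepts with probability at most $1/2+1/(4T)$.

\medskip
\noindent\textbf{Hybrids.} Make these replacements one node at a time, parents before children. When a non-root node $v$ is reached, $P_v$ is uniform and enters the table only through $C_v$. So $C_v$ may be replaced by a fresh uniform string. The key $K_v$ then enters only through $R_v$, and the same holds at the root. The table is thus computed from $(Z_v,R_v)$ and independent randomness, which includes the keys of the children of $v$.

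There are fewer than $16T^2$ nodes. Some step therefore distinguishes $(Z,G(K,Z))$ from $(Z^*,U_\ell)$ in size $\poly(T)$ with advantage more than $1/(32T^3)$. The exponent in $\poly(T)$ is absolute, so for large enough $c_1$ this contradicts Lemma \ref{l:chain}.
\end{proof}

\section{Optimal Speedups and Equivalences}\label{s:speedup}

\subsection{The Predictor-Sampler Game}

The next lemma is unconditional. Its first and last steps adapt \cite{VZ12,HRV13} to a distribution that need not be samplable.

\begin{lemma}[A predictor or a generator]\label{l:game}
There is a constant $c_2$ for which the following holds. Let $s\ge2$, $0<\eta\le1$, and let $r$ be an integer with $2^r\ge8s$. Then at least one of the following exists:
\begin{itemize}
\item[(i)] an $(s,\eta)$-predictor of size at most $(2^r/\eta)^{c_2}$;
\item[(ii)] a $(2^r,2^{-r})$-secure hinted generator of size at most $(rs/\eta)^{c_2}$ with positive stretch.
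\end{itemize}
\end{lemma}

\begin{proof}
For a sufficiently large absolute constant $c_0$, set
\[
N=\lceil2^{12}rs^4/\eta^2\rceil,\qquad \Gamma=\frac{N\eta}{16s},\qquad \Lambda=4s^2N2^r,\qquad S=2^r+(Ns)^{c_0}.
\]
A \emph{test} is a function on contexts $(Q,u)$ that vanishes for all but one value of $|u|$, and for that value equals $D$ or $-D$ for a $\bits$-valued circuit $D$ of size at most $S$. Let $\Theta$ be $\Lambda$ times the convex hull of the tests. Note that $0\in\Theta$.

For real $\theta$ and a bit $b$, let $\loss(\theta,b)=\log(1+2^\theta)-b\theta$. This is the logarithmic loss of giving probability $2^\theta/(1+2^\theta)$ to the outcome $1$. It is convex and $1$-Lipschitz in $\theta$. With $H$ the binary entropy function,
\begin{equation}\label{e:dual}
\loss(\theta,b)=\max_{q\in[0,1]}\big(H(q)+(q-b)\theta\big).
\end{equation}
Consider the value
\[
V=\min_{\theta\in\Theta}\;\max_{(Q,x):\,p_Q(x)>0}\Big(\sum_{i=1}^s\loss\big(\theta(Q,x_{<i}),x_i\big)-\log\frac1{p_Q(x)}\Big).
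\]

Suppose first that $V\le\eta/2$. There are $2^{\poly(s)}$ contexts. By Fact \ref{f:sparse}, an optimal $\theta$ is everywhere within $\eta/(4s)$ of $\Lambda$ times an average of $\poly(\Lambda s/\eta)$ tests. This average takes only $\poly(\Lambda s/\eta)$ values. Store the corresponding probabilities in a table with $\Lambda+O(\log(s/\eta))$ bits of precision, so that rounding adds at most $\eta/(4s)$ to each loss. The resulting circuit satisfies $P_Q(x)\ge2^{-\eta}p_Q(x)\ge(1-\eta)p_Q(x)$, which gives (i).

From now on suppose that $V>\eta/2$.

\medskip
\noindent\textbf{Step 1: Pseudoentropy.} By the min-max theorem there is a random pair $(Q,X)$ on which every $\theta\in\Theta$ has expected total loss at least $h+\eta/2$, where $h=\E\log(1/p_Q(X))\ge0$. Substitute \eqref{e:dual}, with one value of $q$ for each context. The expression is linear in $\theta$ and concave in $q$. A second application of the min-max theorem gives a function $q$ from contexts to $[0,1]$ such that, writing $q_i=q(Q,X_{<i})$ and $h_i=\E H(q_i)$,
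\[
\sum_i h_i+\sum_i\E\big[(q_i-X_i)\,\theta(Q,X_{<i})\big]\ge h+\eta/2\qquad\text{for all }\theta\in\Theta .
\]
Taking $\theta=0$ gives
\begin{equation}\label{e:gain}
\sum_i h_i\ge h+\eta/2 .
\end{equation}
Taking $\theta$ to be $\Lambda$ times a test, and using $\sum_ih_i\le s$, gives $|\E[(q_i-X_i)D(Q,X_{<i})]|\le s/\Lambda$ for every $i$ and every $D$ of size at most $S$. Let $Y_i$ be a bit that equals $1$ with probability $q_i$, given $(Q,X_{<i})$. Applying the last bound to the two restrictions of a distinguisher's final input shows that
\begin{equation}\label{e:nextbit}
(Q,X_{<i},X_i)\text{ and }(Q,X_{<i},Y_i)\text{ are }(S,2s/\Lambda)\text{-indistinguishable.}
\end{equation}

\noindent\textbf{Step 2: The generator.} Draw $N$ independent copies $(Q^j,X^j)$. Let $\sigma^j$ be a uniform preimage of $X^j$ under $Q^j$, and let $\sigma\in\bits^{Ns}$ be their concatenation. Put
\[
\kappa=\lceil Nh+2\Gamma\rceil,\qquad \ell_i=\max\{0,\lfloor Nh_i-2\Gamma\rfloor\},\qquad \ell=\sum_i\ell_i .
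\]
By \eqref{e:gain} and $\Gamma\ge1$,
\[
\ell-\kappa\ge N\eta/2-(s+1)(2\Gamma+1)\ge N\eta/2-6s\Gamma>0 .
\]
In particular $\kappa<\ell\le Ns$. Over $\mathbb F_2$, draw a uniform invertible $Ns\times Ns$ matrix $A$ and uniform $\ell_i\times N$ matrices $B_i$. Write $A\sigma=(K,W)$ with $|K|=\kappa$. The key is $K$, and the hint is
\[
Z=(Q^1,\dots,Q^N,\;A^{-1},\;W,\;B_1,\dots,B_s).
\]
The generator recovers $\sigma$, computes each $X^j=Q^j(\sigma^j)$, and outputs the blocks $R_i=B_i(X^1_i,\dots,X^N_i)$ for $i\in[s]$. Its size is $\poly(Ns)$ and its stretch is positive.

\medskip
\noindent\textbf{Step 3: Security.} We first replace $W$ by a uniform string. Given all $(Q^j,X^j)$, the string $\sigma$ is uniform on a set of size $2^{Ns}\prod_jp_{Q^j}(X^j)$. Each $\log(1/p_{Q^j}(X^j))$ lies in $[0,s]$. By Fact \ref{f:tail}, the set has size at least $2^{Ns-Nh-\Gamma}\ge2^{|W|+\Gamma}$, except with probability $\exp(-2\Gamma^2/(Ns^2))\le2^{-2r}$. Two distinct strings $\sigma$ give the same $W$ with probability $(2^\kappa-1)/(2^{Ns}-1)\le2^{-|W|}$. Since $\Gamma\ge4r$, Fact \ref{f:lhl} shows that the replacement costs at most $2\cdot2^{-2r}$, even given all $(Q^j,X^j)$.

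Next we replace $R_s,R_{s-1},\dots,R_1$ by uniform strings, in this order. When $R_i$ is reached, the distinguisher's input is computed in size $\poly(Ns)$ from $(Q^j,X^j_{\le i})_{j\le N}$ and independent randomness. Replace $X_i^j$ by the corresponding $Y_i^j$, one $j$ at a time. By \eqref{e:nextbit}, this costs at most $2sN/\Lambda$ against circuits of size $2^r$.

Let $J_j$ be minus the logarithm of the probability of the outcome $Y_i^j$, given $(Q^j,X^j_{<i})$. These variables are independent and non-negative, with mean $h_i$. Also $\E J_j^2\le3$, because $p\log^2(1/p)\le3/2$ on $(0,1]$. By Fact \ref{f:tail}, $\sum_jJ_j\ge Nh_i-\Gamma$ except with probability $\exp(-\Gamma^2/(6N))\le2^{-2r}$. If $\ell_i>0$, then $Nh_i-\Gamma\ge\ell_i+\Gamma$. So Fact \ref{f:lhl}, with $C=(Q^j,X^j_{<i})_{j\le N}$, replaces $B_i(Y_i^1,\dots,Y_i^N)$ by a uniform string at cost $2\cdot2^{-2r}$. If $\ell_i=0$ there is nothing to replace.

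At the end the output is uniform and independent of the hint. The total cost is at most $2(s+1)2^{-2r}+2s^2N/\Lambda\le2^{-r}$, which gives (ii).
\end{proof}

\subsection{Equivalences for Learning, Prediction, and Compression}

The following theorem contains Theorems \ref{t:i-speedup}, \ref{t:i-dichotomy} and \ref{t:i-equiv}.

\begin{theorem}[Main Theorem]\label{t:main}
The following statements are equivalent.
\begin{enumerate}
\item Circuits are weakly learnable with membership queries.
\item Circuits are PAC learnable from random examples.
\item For all $s,m$ there is a randomized circuit of size $\poly(s,m)$ with the following property. Let $E(w,x)$ be a circuit of size at most $s$, let $w\in\bits^b$, and let $\mu$ be any distribution. Given $E$, $m$ examples from $\mu$ labelled by $E(w,\cdot)$, and a fresh $x\sim\mu$, it outputs $E(w,x)$ except with probability at most $b/(m+1)$.
\item For all $s$ and $\eta\in(0,1]$ there is an $(s,\eta)$-predictor of size $\poly(s/\eta)$.
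\item For all $s$ there is a circuit $A$ of size $\poly(s)$ such that, for every $G\colon\bits^b\to\bits^{b+1}$ of size at most $s$, $A(G,\cdot)$ accepts no output of $G$ and accepts at least a third of $\bits^{b+1}$.
\item For all $t\ge2$ there are circuits $\mathsf{Enc},\mathsf{Dec}$ of size $\poly(t)$ such that, for all $x,y$ of length at most $t$, we have $\mathsf{Dec}(\mathsf{Enc}(x,y),y)=x$ and $|\mathsf{Enc}(x,y)|\le\KC^t(x\mid y)+O(\log t)$.
\item For some constant $c$, circuits of size $\poly(t)$, given $j$ and strings $x,y$ of length at most $t$, accept if $\KC^t(x\mid y)\le j$ and reject if $\KC(x\mid y)>j+c\log t$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(4)$: Suppose that circuits of size $s'\ge2$ have $(s')^a$-learners with queries, where $a\ge1$. Put $n=s/\eta$. We may assume that $n$ is large, by decreasing $\eta$. Take $c_1,c_2$ to be integers, and set
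\[
\lambda=\lceil2ac_1c_2\log n\rceil,\qquad r=c_1\lambda,\qquad g=\lceil(rn)^{c_2}\rceil .
\]
For large $n$ we have $(g\lambda)^{c_1}\le n^{2c_1c_2}$, so the hypotheses of Lemma \ref{l:tree} hold. That lemma excludes alternative (ii) of Lemma \ref{l:game}. Alternative (i) is a predictor of size $\poly(n)$.

\smallskip
In the remaining implications we use predictors with $\eta=1/4$.

\smallskip
$(4)\Rightarrow(3)$: Insert $x$ among the $m$ example points at a uniform position $I$. The resulting sequence $x_1,\dots,x_{m+1}$ is independent of $I$. Let $Q$ be the sampler that draws $w'\in\bits^b$ and outputs $(E(w',x_i))_{i\le m+1}$. The true label sequence $y$ has $P_Q(y)\ge\frac34\,2^{-b}$. Hence at most $b$ positions have $P(y_i\mid Q,y_{<i})\le1/2$. Output the more likely bit under $P(\cdot\mid Q,y_{<I})$. It is wrong with probability at most $b/(m+1)$.

\smallskip
$(3)\Rightarrow(2)\Rightarrow(1)$: Let $E$ be a universal circuit and take $m=\lceil b/(\varepsilon\delta)\rceil$. Fixing the sample and the coins gives a hypothesis, and Markov's inequality bounds its error. The second implication follows by taking $\varepsilon=\delta=1/10$.

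\smallskip
$(4)\Rightarrow(5)$: Accept $y$ if $P_G(y)<\frac34\,2^{-b}$. No output of $G$ is accepted, and at most $\frac43\,2^b$ strings are rejected.

\smallskip
$(4)\Rightarrow(6)$: Let $Q$ choose a length at most $t$, each with probability at least $1/(2t+2)$, and then a uniform program of that length. It runs the program on $y$ for $t$ steps and outputs a fixed-length encoding $\bar x$ of the result $x$. Then $P_Q(\bar x)=\Omega(2^{-\KC^t(x\mid y)}/t)$. Apply arithmetic coding. The conditional probabilities assign disjoint subintervals of $[0,1)$ to the strings, and the interval of $\bar x$ has length $P_Q(\bar x)$. The codeword names a dyadic interval inside it, using $\lceil\log(1/P_Q(\bar x))\rceil+1$ bits. Encoding and decoding proceed bit by bit with exact arithmetic, in size $\poly(t)$.

\smallskip
$(6)\Rightarrow(7)$: Let $c'\log t$ bound the loss in (6), with $c'$ an integer. Use the first smallest pair of circuits achieving this bound, which is computable from $t$ by exhaustive search. Accept if $|\mathsf{Enc}(x,y)|\le j+c'\log t$. Every accepted input has $\KC(x\mid y)\le j+O(\log t)$.

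\smallskip
$(5)\Rightarrow(1)$ and $(7)\Rightarrow(1)$: This is the standard passage from refutation to prediction \cite{Vad17}. We may assume that $s$ is large. Describe circuits of size $s$ by $b=\poly(s)\ge s$ bits. We first obtain a test on $m$ labelled points that rejects all realizable labels, and accepts uniform labels with probability at least $1/3$. Under (5), take $m=b+1$ and let $G$ map a description to its labels. Under (7), take $m=2b$. Given the points, realizable labels have $\KC^t\le b+O(\log s)$ for some $t=\poly(s)$, whereas half of all label strings have $\KC\ge2b-1$. So the complement of the circuit in (7) is such a test.

Let $\pi_i$ be the acceptance probability on $m$ points from $\mu$ when the first $i$ labels are correct and the others are uniform. Then $\pi_0\ge1/3$ and $\pi_m=0$. To predict $f(x)$, put $x$ at a uniform position $i$ and fill the other positions with examples. Use correct labels before position $i$ and uniform labels from $i$ on. Output the $i$-th label, negated if the test accepts. For each $i$ this is correct with probability $1/2+\pi_{i-1}-\pi_i$, so the advantage is at least $1/(3m)$.
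\end{proof}

\section{Hardness of Learning from Random CNFs}\label{s:feige}

Fix $k\ge3$. A random clause has $k$ distinct variables out of $n$, chosen uniformly, with uniform signs. A random $k$-CNF is a sequence of $m$ independent random clauses. A \emph{refuter} is a circuit that accepts no satisfiable $k$-CNF with these parameters, and accepts a random one with probability at least $1-1/n$. Throughout this section $n$ is sufficiently large.

\begin{corollary}[Refutation at the first-moment bound]\label{c:52}
If circuits are weakly learnable with membership queries, then 3CNFs with $m=\lceil5.2n\rceil$ clauses have polynomial-size refuters.
\end{corollary}

\begin{proof}
Given the variables of the clauses, let $Q$ choose a uniform assignment and then, for each clause, one of the seven sign patterns that the assignment satisfies. With $O(\log m)$ coins per clause, each of the seven has probability at least $(1-1/m)/7$. So every satisfiable sign vector $y$ has $p_Q(y)\ge\frac14\,2^{-n}7^{-m}$. Accept if $P_Q(y)<\frac3{16}\,2^{-n}7^{-m}$. The fraction of sign vectors not accepted is at most $\frac{16}3\,2^n(7/8)^m$. This is $2^{-\Omega(n)}$, because $5.2\log(8/7)>1$.
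\end{proof}

For restricted classes we prove the following.

\begin{theorem}[Refutation from learning formulas or DNFs]\label{t:feige}
Let $k\ge3$.
\begin{itemize}
\item[(i)] If monotone read-once formulas on $d$ variables have $\poly(d)$-learners, then for some constant $\Delta$, $k$-CNFs with $\Delta n$ clauses have polynomial-size refuters.
\item[(ii)] If $q(d)$-term DNFs on $d$ variables have $\poly(d)$-learners for some $q(d)=\omega(\log d)$, then for every $\varepsilon\in(0,1]$, $k$-CNFs with $\lceil n^{1+\varepsilon}\rceil$ clauses have polynomial-size refuters.
\end{itemize}
\end{theorem}

Prediction of formulas reduces to prediction of deterministic finite automata \cite{PW90}, so Theorem \ref{t:i-feige} follows. The complement of a $q$-term DNF is an intersection of $q$ halfspaces. Hence the conclusion of (ii) also holds if intersections of $\omega(\log d)$ halfspaces are learnable.

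\subsection{A Hard Distribution of Satisfiable Formulas}

Call a distribution on $k$-CNFs \emph{dense} if it gives each formula at most $n$ times its probability under the uniform distribution.

\begin{lemma}[A refuter or a dense model]\label{l:dense}
For all $S$ and $\delta\in(0,1)$, either there is a refuter of size $\poly(S,m,n,1/\delta)$, or there is a distribution $\Phi$ on satisfiable formulas that is $(S,\delta)$-indistinguishable from a dense distribution $\Phi^*$.
\end{lemma}

\begin{proof}
One player chooses a pair $(\Phi,\Phi^*)$, where $\Phi$ is supported on satisfiable formulas and $\Phi^*$ is dense. These pairs form a compact convex set. The other player chooses a convex combination $D$ of circuits of size $S$ and their complements. The payoff is $\E D(\Phi)-\E D(\Phi^*)$.

If the second alternative fails, the min-max theorem gives one $D$ with payoff more than $\delta$ against every pair. Let $\theta$ be the minimum of $D$ on satisfiable formulas. Then $\E D(\Phi^*)<\theta-\delta$ for every dense $\Phi^*$. By Fact \ref{f:sparse}, a short average $D'$ is within $\delta/4$ of $D$ everywhere. Accept $\varphi$ if $D'(\varphi)<\theta-\delta/4$. No satisfiable formula is accepted. Every formula that is not accepted has $D\ge\theta-\delta/2$, so the uniform distribution on these formulas is not dense. They therefore have measure less than $1/n$.
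\end{proof}

We cannot take $\Phi^*$ to be uniform, since a random formula contains an obvious contradiction with inverse polynomial probability. The parities in the next construction remove the resulting bias.

\subsection{Sending Bits to a Satisfying Assignment}

Fix an integer $c\ge2$, and put $r=\lceil3^k\ln(20c)\rceil$. Let $N\ge n$ and $P=2cN$, and assume that $m\ge rP$. For a formula $\varphi$ and a string $\beta\in\bits^N$, the random message $\mathsf{Send}(\varphi,\beta)=(C,I,w)$ is generated as follows.
\begin{enumerate}
\item Draw a uniform $\rho\in\bits^P$. For $i\in[P]$, let $C_{i,\rho_i}$ be the $i$-th block of $r$ clauses of $\varphi$, and let $C_{i,1-\rho_i}$ be a block of $r$ fresh random clauses.
\item Draw a uniform sequence $I_1,\dots,I_N$ of disjoint $c$-element subsets of $[P]$.
\item For $j\in[N]$, put $w_j=\beta_j\oplus\bigoplus_{i\in I_j}\rho_i$.
\end{enumerate}

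\begin{lemma}[Hiding]\label{l:hide}
If $\varphi$ is drawn from a dense distribution, then for every fixed $\beta$ the message is within statistical distance $n^{1-c/2}$ of $(C,I,U_N)$. The latter distribution does not depend on $\beta$.
\end{lemma}

\begin{proof}
For uniform $\varphi$, the pair $(C,\rho)$ is uniform. For dense $\varphi$ it therefore has a density $F_C(\rho)\le n$ with respect to the uniform distribution, and $\E F^2\le n$. All expectations in this proof are uniform, and $\widehat F_C$ denotes the Fourier transform in $\rho$.

For $J\subseteq[N]$ let $I_J=\bigcup_{j\in J}I_j$. For fixed $I$, the joint density of $C$ and $u=w\oplus\beta$ is
\[
\sum_{J\subseteq[N]}\widehat F_C(I_J)\,(-1)^{\sum_{j\in J}u_j}.
\]
The term $J=\emptyset$ is the density of $(C,U_N)$. If $|J|=j$, then $I_J$ is a uniform $cj$-element subset of $[P]$. By Cauchy--Schwarz and Parseval, the square of the statistical distance is at most
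\[
\E_{C,I}\sum_{J\ne\emptyset}\widehat F_C(I_J)^2=\sum_{j=1}^N\frac{\binom Nj}{\binom{2cN}{cj}}\;\E_C\sum_{|A|=cj}\widehat F_C(A)^2 .
\]
For $1\le j\le N$ we have $\binom{2cN}{cj}\ge\binom{2N}{j}^c\ge\binom NjN^{c-1}$. The sum is thus at most $N^{1-c}\E F^2\le n^{2-c}$.
\end{proof}

To decode, introduce one Boolean variable $z_\ell$ for each of the $2n$ literals $\ell$. For $j\in[N]$ and $b\in\bits$, the message determines a monotone formula $\Psi_{j,b}$ by
\[
H_{i,e}(z)=\bigwedge_{\gamma\in C_{i,e}}\;\bigvee_{\ell\in\gamma}z_\ell,
\qquad
\Psi_{j,b}(z)=\bigvee_{\substack{e\in\bits^{I_j}\\ \bigoplus_ie_i=b\oplus w_j}}\;\bigwedge_{i\in I_j}H_{i,e_i}(z).
\]
All the formulas $\Psi_{j,b}$ have the same shape, with $W=2^{c-1}crk$ leaves. Only the literals at the leaves vary. Crucially, $W$ does not depend on $N$.

Call $z$ a \emph{good view} of an assignment $\alpha$ if $z_\ell=1$ for all $n$ literals true under $\alpha$, and $z_\ell=0$ for at least $0.9n$ of the false ones.

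\begin{lemma}[Decoding]\label{l:decode}
Fix $\varphi$, a satisfying assignment $\alpha$, a good view $z$ of $\alpha$, and $\beta$. Then $\Psi_{j,\beta_j}(z)=1$ for all $j$. Moreover, given $\rho$ and $I$, there are independent events $E_1,\dots,E_N$, each of probability at least $0.95$, such that $E_j$ implies $\Psi_{j,1-\beta_j}(z)=0$.
\end{lemma}

\begin{proof}
Since $\alpha$ satisfies $\varphi$, we have $H_{i,\rho_i}(z)=1$ for all $i$. The term $e=\rho|_{I_j}$ gives the first claim. In a fresh clause, all literals have $z_\ell=0$ with probability at least $((0.9n-k)/(2n))^k\ge3^{-k}$. So $H_{i,1-\rho_i}(z)=1$ with probability at most $(1-3^{-k})^r\le1/(20c)$.

Let $E_j$ be the event that $H_{i,1-\rho_i}(z)=0$ for all $i\in I_j$. These events depend on disjoint sets of fresh clauses. Every term of $\Psi_{j,1-\beta_j}$ has $e_i\ne\rho_i$ for some $i\in I_j$, so it vanishes under $E_j$.
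\end{proof}

\subsection{From Learners to Refuters}

\begin{proof}[Proof of Theorem \ref{t:feige}]
Suppose that the class has $d^a$-learners, for an integer $a\ge1$. Set
\[
T=n^{3a},\qquad \delta=n^{-(9a+3)},\qquad c=18a+8,\qquad L=\lceil(9a+3)\log n\rceil .
\]
This fixes the constants $r$ and $W$. We use a complete $B$-ary tree, where
\[
\text{in (i):}\quad B=W^{6a+1},\;\;\Delta=2rcB;\qquad\qquad\text{in (ii):}\quad B=\lfloor n^\varepsilon/(2rc)\rfloor .
\]
In both cases $2\le B\le n$, and $\mathsf{Send}$ is defined for $N=Bn$. Let the depth $t$ be least such that the number of leaves $M=B^t$ is at least $n^{6a+1}$. Then $M\le n^{6a+2}$, and there are fewer than $M$ internal nodes. In (i) we have $W^t\le Wn$, and in (ii) we have $t=O(1)$. In both cases $d:=2nLW^t\le n^3$, so the class has a $T$-learner on $d$ variables.

Let $S$ be a sufficiently large polynomial in $n$. By Lemma \ref{l:dense}, it suffices to derive a contradiction from an $(S,\delta)$-indistinguishable pair $\Phi,\Phi^*$.

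\medskip
\noindent\textbf{Construction.} At each internal node $v$, independently draw $\varphi_v\sim\Phi$ and let $\alpha_v$ be its first satisfying assignment. At each leaf $v$, draw a uniform label $y_v$ and let $\alpha_v=(y_v,\dots,y_v)\in\bits^n$. Each internal node $v$ publishes $\mathsf{Send}(\varphi_v,\beta_v)$, where $\beta_v$ concatenates the assignments of its $B$ children.

We define a monotone formula $F_{v,\ell}(z)$ for each node $v$ and literal $\ell$. At the root, $F_{v,\ell}=z_\ell$. Suppose that $u$ is the $g$-th child of $v$, and that $\ell$ asserts that variable $i$ equals $b$. Then $F_{u,\ell}$ is $\Psi_{(g-1)n+i,\,b}$ for the message of $v$, with each $z_{\ell'}$ replaced by $F_{v,\ell'}$. At depth $t$ these formulas have one fixed shape, with $W^t$ input positions.

For a leaf $v$, consider the formulas $F_{v,\ell}$ for the first $L$ positive literals. The point $x_v\in\bits^d$ has one block of $2n$ bits for each of their $LW^t$ input positions. Each block is the indicator vector of the literal in that position. Thus $x_v$ depends only on the messages.

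The target $f$ is the conjunction of $L$ copies of the fixed shape. Each input position is replaced by the OR of those $n$ bits of its block whose literals are true under the root assignment. So $f$ is a monotone read-once formula. If $z^0$ lists the truth values of the literals under the root assignment, then
\[
f(x_v)=\bigwedge_{\ell}F_{v,\ell}(z^0),
\]
where $\ell$ ranges over the first $L$ positive literals. In case (ii), each of the $L$ copies is a monotone function of $W^t=O(1)$ ORs, and so is a CNF with at most $2^{W^t}$ clauses. Hence $\neg f$ is a DNF with $O(\log n)\le q(d)$ terms. Complementing the labels and the hypothesis, the learner applies to $f$ in this case too.

\medskip
\noindent\textbf{Correctness of the labels.} Fix all formulas and assignments, and reveal the messages from the root down. Let $z^v=(F_{v,\ell}(z^0))_\ell$. At the root this is a good view. Suppose that $z^v$ is a good view of $\alpha_v$, and let $u$ be a child of $v$. By Lemma \ref{l:decode} and Fact \ref{f:tail}, $z^u$ is a good view of $\alpha_u$ except with probability $e^{-n/200}$. If $u$ is a leaf with $y_u=1$, then $f(x_u)=1$. If $u$ is a leaf with $y_u=0$, then $f(x_u)=0$ except with probability $20^{-L}$. So $f(x_u)=y_u$ at all leaves, except with probability at most $M(e^{-n/200}+20^{-L})\le2M\delta$.

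Run the learner on examples $(x_v,y_v)$ for uniform leaves $v$, and accept if its hypothesis is correct at a fresh uniform leaf. This experiment accepts with probability at least $1/2+1/T-2M\delta$.

\medskip
\noindent\textbf{Hybrids.} Let $\mathcal M$ be the distribution $(C,I,U_N)$ of Lemma \ref{l:hide} for $\Phi^*$. Replace the messages by independent samples from $\mathcal M$, parents before children. When $v$ is reached, $\alpha_v$ is no longer used in the experiment, and $\varphi_v$ is used only in the message of $v$. With all other randomness fixed, the experiment is a circuit of size $\poly(M,T,m)\le S$ in $\varphi_v$. We may therefore draw $\varphi_v$ from $\Phi^*$, at cost $\delta$. Lemma \ref{l:hide} then replaces the message, at cost $n^{1-c/2}=\delta$.

In the last hybrid the labels are independent of the points. The learner sees at most $T$ of the $M$ labels, so the experiment accepts with probability at most $1/2+T/(2M)$. Altogether,
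\[
\frac1T\;\le\;\frac T{2M}+4M\delta\;\le\;\frac1{2nT}+\frac4{nT},
\]
which is a contradiction.
\end{proof}

\section{Open Problems and Further Research Directions}

\noindent\textbf{$\bullet$ Uniform Reductions.} Our advice contains hard instances together with their solutions. Does a uniform learner for circuits give a uniform refuter for random 3CNFs with $O(n)$ clauses?

\medskip
\noindent\textbf{$\bullet$ DNFs at Constant Density.} With $O(n)$ clauses the tree has logarithmic depth, and we obtain a formula rather than a small DNF. Does Feige's hypothesis imply that DNFs are hard to learn?

\medskip
\noindent\textbf{$\bullet$ Long Witnesses.} Theorem \ref{t:main} rules out explanations from which the data can be generated. Does the hardness of learning follow from the average-case hardness of an arbitrary problem in $\mathsf{NP}$, whose witnesses may be long and can only be checked?

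\medskip
\noindent\textbf{$\bullet$ Online Learning.} The proof of $(4)\Rightarrow(3)$ makes at most $b$ mistakes on any sequence of points known in advance. Does PAC learnability of circuits imply a polynomial mistake bound when the points arrive one at a time?

\end{document}
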